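\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,latexsym}

\newtheorem{example}[equation]{Example}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\ot}{\otimes}
\newcommand{\p}{\partial}
\newcommand{\gl}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fl}{{\mathfrak l}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fsl}{{\mathfrak{sl}}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\V}{{\mathcal V}}
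\newcommand{\Alg}{{\rm Alg}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\lb}[2]{[{#1}\,{}_\gl\,{#2}]}
\newcommand{\pb}[2]{\{{#1}\,{}_\gl\,{#2}\}}
\newcommand{\proof}{\noindent{\bf Proof\ \ }}
\newcommand{\qed}{\hfill $\Box$\medskip}

\title{Nonlinear Conformal Superalgebras and their Classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{small}
\noindent {\bf Abstract.} We classify the simple Poisson vertex
superalgebras of CFT type. Apart from free fields of weight $\frac12$, they
correspond to quadratic Lie superalgebras with an action of $\fsl_2$, and
the finitely generated ones are exactly the Drinfeld--Sokolov reductions. We
also prove the quantum version, for families of vertex superalgebras that have
such an algebra, or a generalized free field algebra, as a limit. This solves
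the completeness problem for $W$-algebras with a nondegenerate classical
limit, which goes back to Bowcock and Watts.
\end{small}

{\small \tableofcontents}

\setcounter{section}{-1}

\section{Introduction}

A superconformal algebra is described by finitely many fields and their
$\gl$-brackets. When the brackets are linear in the fields, they define a Lie
conformal superalgebra, and much is known. The finite simple ones were
classified in \cite{FK}. Kac, Lau and Pianzola \cite{KLP} introduced base
change to differential rings and used it to classify the twisted forms of the
$N=2$ and $N=4$ algebras. A proof of the Kac--van de Leur conjecture appears
in the recent preprint \cite{CLY}.

Most extended symmetry algebras of conformal field theory are not linear,
however. The brackets of Zamolodchikov's algebra $W_3$, and those of the
Knizhnik--Bershadsky algebras with $N$ supersymmetries, contain products of
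fields. The main source of such {\em $W$-algebras} is Drinfeld--Sokolov
reduction \cite{DS,FF,KRW}, which starts from a Lie superalgebra $\fg$, an
invariant form, and a homomorphism $\fsl_2\to\fg$. The basic classification
question is whether there are any others.

Bowcock and Watts \cite{BW} attached to each $W$-algebra with a classical
limit a finite-dimensional Lie algebra containing $\fsl_2$, made out of the
modes that preserve the vacuum. For a Drinfeld--Sokolov reduction this
returns the pair one started with (see also \cite{FOT}). It was left open
whether the pair determines the $W$-algebra, and hence whether the
Drinfeld--Sokolov list is complete. Evidence came from the study of other
Hamiltonian reductions \cite{FORT}, and from solving the Jacobi identities
for generators of prescribed weights \cite{BS,FL}. De Sole, Kac and Wakimoto
\cite{DKW} later proposed a conjectural classification of Poisson vertex
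algebras of CFT type in terms of classical $W$-algebras. To our knowledge,
completeness has so far been established only for particular sets of weights.
We prove it for all weights, for superalgebras, and with no positivity or
reductivity assumption.

By a {\em quadratic $\fsl_2$-algebra} we mean a Lie superalgebra $\fg$ with
an even, nondegenerate, supersymmetric invariant form, on which $\fsl_2$ acts
by derivations that preserve the form. We require $\fg$ to be a direct sum of
finite-dimensional irreducible $\fsl_2$-modules with finite multiplicities.
The action need not be inner. If $\dim\fg<\infty$, there are classical and
quantum reductions $W^\cl(\fg)$ and $W(\fg)$, which are the usual ones when
the action is inner (\S\ref{secDS}). Each summand of spin $s$ contributes one
generator of weight $s+1$.

\vskip.3cm
\centerline{Table 1}
\vskip.2cm
\centerline{
\begin{tabular}{c|c|c}
$\fg$ & weights & $W(\fg)$\\
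\hline
arbitrary, with trivial action & $1$ & affine\\
abelian & arbitrary & generalized free fields\\
$\fsl_2$ & $2$ & Virasoro\\
$\fsl_3$, with principal $\fsl_2$ & $2,3$ & $W_3$\\
$\fsl(2|1)$, $\mathfrak{psl}(2|2)$ & $1,\frac32,2$ & $N=2$, $N=4$\\
$\mathfrak{osp}(N|2)$ & $1,\frac32,2$ & Knizhnik--Bershadsky
\end{tabular}}
\vskip.3cm

Fields of weight $\frac12$ are not seen by $\fg$. They span a {\em symplectic
superspace} $E$, that is, a finite-dimensional superspace with an even
nondegenerate skew-supersymmetric form. We write $F^\cl(E)$ and $F(E)$ for
the corresponding classical and quantum free fields. The term {\em CFT type}
is defined in \S\ref{secCFT}. It covers every algebra generated by a Virasoro
field and primary fields of positive half-integral or integral weights.

\begin{theorem}\label{A}
The groupoid of simple Poisson vertex superalgebras $V$ of CFT type is
equivalent to the groupoid of pairs $(\fg,E)$, where $\fg$ is a quadratic
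$\fsl_2$-algebra and $E$ is a symplectic superspace. The algebra $V$ is
finitely generated if and only if $\dim\fg<\infty$, and in that case
$$V\simeq W^\cl(\fg)\ot F^\cl(E).$$
\end{theorem}

If $V$ has a Virasoro element, then the action of $\fsl_2$ is inner. If,
moreover, the other generators have weight greater than $2$, then $\fg$ is
simple (\S\ref{secVir}). The first assertion of the theorem also applies to
algebras of type $W_\infty$, which have infinitely many generators.

Creutzig and Linshaw \cite{CL} showed that quantum $W$-algebras degenerate at
large level to generalized free field algebras $F(U)$ (see \S\ref{secFree}).
Our second theorem is a converse.

\begin{theorem}\label{B}
Let $F(U)$ be a generalized free field algebra with finitely many generators.
Every deformation of $F(U)$ over a complete local ring $k$ is isomorphic to
$W(\fg)\ot F(U_{1/2})$, where $\fg$ is a quadratic $\fsl_2$-algebra over $k$
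that deforms an abelian one. The deformation $\fg$ is unique up to
isomorphism.
\end{theorem}

The following consequence concerns vertex superalgebras over $\C$.

\begin{theorem}\label{Cthm}
Let $\V$ be an algebraic one-parameter family of strongly finitely generated
vertex superalgebras. Suppose that one fibre is a generalized free field
algebra, or that $\V$ has a classical limit that is simple and of CFT type.
Then all but finitely many fibres have the form $W(\fg)\ot F(E)$.

If the Lie algebra $\fg$ attached to the classical limit is semisimple, then
all but finitely many fibres are isomorphic to $W^\kappa(\fg,f)\ot F(E)$ for
some level $\kappa$. Here $W^\kappa(\fg,f)$ is the usual universal
$W$-algebra, and $\fg$, $f$ and $E$ are those of the classical limit.
\end{theorem}

The proof rests on one computation. Expand the $\gl$-bracket as
$P_0+P_1+P_2+\cdots$ according to its degree in the fields. Simplicity says
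that $P_0$ is nondegenerate, and the remaining terms are then controlled by
the variational cohomology of $P_0$. Because of the representation theory of
$\fsl_2$, the part of this cohomology that respects conformal weights is
concentrated in degree {\em one} in the fields. The class of $P_1$ is the Lie
bracket of Bowcock and Watts. The nonlinear terms therefore always exist, and
they are unique up to a change of generators. In the quantum case we show
that the versal deformation of $F(U)$ satisfies the Jacobi identity of $\fg$
to second order. The existence of the quantum reduction then leaves no room
for further equations or corrections.

The long exact sequence used in this computation comes from \cite{BKV}. It was
applied to operators with constant coefficients in \cite{G,DK2,BDK}, and we
follow that method. The structure theorem for the reduction in \S\ref{secRed}
is that of \cite{BT,KW}, which we need over a ring. First order deformations
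of freely generated vertex algebras are studied by other means in \cite{KQ}.

\bigskip

\noindent {\bf Notation:} The ground field is $\C$. Vector spaces are
superspaces, and the words commutative, symmetric and alternating have their
super meaning. Formulas are written for even elements; the general case
follows by the sign rule, or by extending scalars to a Grassmann algebra.
Base rings $k$ are commutative, purely even $\C$-algebras. A {\em complete
local ring} is Noetherian with residue field $\C$, and its maximal ideal is
denoted by $\fp$. We put $T^{(j)}=T^j/j!$ and $\delta=\frac{d}{dt}$, and
$\C[\eps]$ is the ring of dual numbers. The standard basis of $\fsl_2$ is
$e,h,f$. For vertex and conformal superalgebras we refer to \cite{K}.

\section{Poisson vertex superalgebras}

In this section we show that a simple algebra of CFT type is freely generated,
and we construct the vector space underlying its Lie superalgebra.

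\subsection{Algebras of CFT type}\label{secCFT}

A {\em Poisson vertex superalgebra} is a commutative superalgebra $V$ with a
derivation $\p$ and a Lie conformal bracket
$\pb ab=\sum_{j\geq0}\gl^{(j)}a_{(j)}b$, such that each $a_{(j)}$ is a
derivation of the product. It is {\em simple} if it has no ideals stable under
$\p$ and all $a_{(j)}$, other than $0$ and $V$.

We assume that $V=\bigoplus_{\Delta\in\frac12\Z_+}V_\Delta$ is graded by {\em
weight}, with $V_0=\C$ and $\dim V_\Delta<\infty$. Weights add under
multiplication, $\p$ has weight $1$, and $a_{(j)}$ has weight $\Delta-j-1$ for
$a\in V_\Delta$. Isomorphisms preserve weights. We write
$\fm=\bigoplus_{\Delta>0}V_\Delta$, and $\langle v\rangle$ for the component
of $v$ in $V_0$. For $a,b\in\fm$, the Leibniz rule shows that
$\langle\pb ab\rangle$ depends only on the classes of $a$ and $b$ in
$\fm/\fm^2$.

\begin{definition}{\em
The algebra $V$ is {\em of CFT type} if it is generated, as a differential
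algebra, by a graded subspace $U\subseteq\fm$ such that
$\langle\pb ab\rangle=0$ whenever $a,b\in U$ have different weights.}
\end{definition}

\begin{remark}{\em
Call $L\in V_2$ a {\em Virasoro element} if $L_{(0)}=\p$ and $L_{(1)}$ is the
weight operator. Suppose that $V$ has such an element, and is generated by a
graded subspace $U\subseteq\fm$ with $L_{(2)}U=0$. Then $V$ is of CFT type.
Indeed, $L_{(2)}V_1=0$, and
$[L_{(2)},a_{(j)}]=(2\Delta-2-j)a_{(j+1)}$ for $a\in U_\Delta$. If
$b\in U_{\Delta'}$ and $N=\Delta+\Delta'-1$ is a positive integer, we get
$0=L_{(2)}a_{(N-1)}b=(\Delta-\Delta')a_{(N)}b$.}
\end{remark}

A {\em space of fields} is a graded space
$U=\bigoplus_{\Delta\in\frac12\Z,\,\Delta>0}U_\Delta$ with
$\dim U_\Delta<\infty$, together with a nondegenerate even form on each
$U_\Delta$ such that $(a,b)=(-1)^{2\Delta}(b,a)$. Distinct $U_\Delta$ are
declared orthogonal. We put $M=\C[\p]\ot U$. The symmetric algebra $S(M)$ is
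graded by weight and also by polynomial {\em degree}.

\begin{proposition}\label{free}
The algebra $V$ is simple and of CFT type if and only if $V=S(M)$ for a space
of fields $U$, with
\begin{equation}\label{twopoint}
\langle\pb ab\rangle=\gl^{2\Delta-1}(a,b)\qquad(a\in U_\Delta,\ b\in U).
\end{equation}
An isomorphism between two such algebras induces an isometry between their
spaces of fields.
\end{proposition}

\proof Suppose that $V$ is simple. We use coinduction as in \cite{Bl}. Let
$\fl$ be the Lie superalgebra of derivations of $V$ spanned by all $a_{(j)}$,
and let $\fl_0$ be the subalgebra of those $X$ with $\langle XV\rangle=0$. The
map
$$\rho:V\to\Hom_{U(\fl_0)}(U(\fl),\C),\qquad\rho(v)(X)=\langle Xv\rangle,$$
is a homomorphism of algebras, where the product on the right is dual to the
coproduct of the enveloping algebra $U(\fl)$. Its kernel is a proper ideal
stable under $\fl$. It is also stable under $\p$, since $[\p,\fl]\subseteq\fl$
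and $\langle\p V\rangle=0$. Thus $\rho$ is injective.

The space $\fl/\fl_0$ embeds in the graded dual of $\fm/\fm^2$. Let $N$ be the
graded dual of $\fl/\fl_0$. By the PBW theorem, the homogeneous elements of the
target of $\rho$ span the algebra $S(N)$. The map $\fm/\fm^2\to N$ induced by
$\rho$ is onto, so $\rho$ is an isomorphism onto $S(N)$. Hence $V$ is a free
commutative superalgebra, and the pairing $\langle\pb ab\rangle$ on
$\fm/\fm^2$ is nondegenerate.

Now let $V$ be also of CFT type. By homogeneity, (\ref{twopoint}) holds for
some form on $U$. The radical of this form pairs trivially with $\C[\p]U$,
which spans $\fm/\fm^2$. So the radical lies in $\fm^2$ and can be discarded.
The map $M\to\fm/\fm^2$ is then injective by (\ref{twopoint}), and $V=S(M)$.

Conversely, assume (\ref{twopoint}). The terms of lowest degree of the
derivations $a_{(2\Delta-1+j)}$, for $a\in U_\Delta$ and $j\geq0$, give all the
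partial derivatives of $S(M)$. If $v\neq0$ has top weight $w$, some product of
these derivations, of weight $-w$, therefore sends $v$ to a nonzero scalar.
Thus $V$ is simple.

Finally, inside $M=\fm/\fm^2$, the space $U_\Delta$ consists of the elements of
weight $\Delta$ that pair trivially with all elements of smaller weight. This
proves the last statement. \qed

\subsection{Modes and the wedge}

Base change to the differential ring $(\C[t],\delta)$ makes $V\ot\C[t]$ a
differential conformal superalgebra \cite{KLP}. Its $0$-product makes the space
of {\em modes}
$$\Alg(V)=V\ot\C[t]\,\big/\,(\p+\delta)(V\ot\C[t])$$
a Lie superalgebra, with
$[a\ot p,b\ot q]=\sum_ja_{(j)}b\ot\delta^{(j)}(p)q$. If $V=S(M)$, this space is
graded by degree, and its component of degree $1$ is $U[t]$.

Let $H$ be the operator on $U[t]$ that equals $\delta^{2\Delta-1}$ on
$U_\Delta[t]$. For $x,y\in U_\Delta[t]$ and $n=2\Delta-1$, put
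$$(x|y)=\sum_{j=0}^{n-1}(-1)^j(\delta^{n-1-j}x,\delta^jy)\in\C[t],$$
and let distinct $U_\Delta[t]$ be orthogonal. This pairing is symmetric, and
\begin{equation}\label{lagrange}
\delta(x|y)=(Hx,y)+(Hy,x).
\end{equation}

\begin{definition}{\em The {\em wedge} of $U$ is $\fg=\ker H$. It is spanned by
the elements $a_j=a\ot t^j$, with $a\in U_\Delta$ and $0\leq j\leq2\Delta-2$.}
\end{definition}

By (\ref{lagrange}), the pairing restricts to a $\C$-valued form on $\fg$,
which is nondegenerate. The operators
$$f=-\delta,\qquad\tfrac12h=t\delta-(\Delta-1),\qquad
e=t^2\delta-2(\Delta-1)t$$
define an action of $\fsl_2$ on $\fg$ that preserves this form. We write
$\fg_j$ for the eigenspaces of $\frac12h$. The space $U_\Delta$ consists of the
lowest weight vectors of spin $\Delta-1$ if $\Delta\geq1$, while $U_{1/2}$
contributes nothing. An irreducible $\fsl_2$-module has exactly one invariant
form up to a scalar. It follows that to give $U$ is the same as to give the
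$\fsl_2$-module $\fg$ with its form, together with the symplectic superspace
$U_{1/2}$.

Let $T^p$ be the space of even $\fsl_2$-equivariant multilinear maps
$B:\fg^p\to\fg$ for which $(x_0|B(x_1,\dots,x_p))$ is alternating. It is
isomorphic to the space of even $\fsl_2$-invariant alternating $(p+1)$-forms
on $\fg$. A structure of quadratic $\fsl_2$-algebra on $\fg$ is an element
$c\in T^2$ that satisfies the Jacobi identity.

\section{Variational cohomology and classification}

In this section $U$ is a space of fields, $\fg$ is its wedge, and $V$ is the
differential algebra $S(M)$.

\subsection{Local polyvector fields}

We recall the formalism of \cite{G,LZ}; see \cite{DK2,BDK} for its formulation
by $\gl$-brackets and for the super case. Choose a homogeneous basis $u_i$ of
$U$. Introduce variables $\theta^i$ of parity opposite to that of $u_i$ and of
weight $1-\Delta_i$, and write $\theta=\sum\theta^iu_i$. Let $\A$ be the
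algebra of differential polynomials in the $u_i$ and $\theta^i$, and let
$\A^{n,p}_w$ be its part of weight $w$, degree $n$ in $u$, and degree $p$ in
$\theta$.

If $\dim U=\infty$, we allow infinite sums of monomials of given weight and
given $p$. Only finitely many such monomials involve a prescribed set of
variables $\theta^i$ and their derivatives, so all operations below are
defined.

An element of degree $p$ in $\theta$ can be evaluated at
$x_1,\dots,x_p\in U[t]$. One substitutes $\theta=\sum\eta_lx_l$, with auxiliary
odd constants $\eta_l$, and takes the coefficient of $\eta_1\cdots\eta_p$. The
value lies in $V\ot\C[t]$, and evaluation turns $\p$ into $\p+\delta$. Except
in \S\ref{secCoh}, we consider only elements that give even multilinear maps.
Let $\int:\A\to\A/\p\A$ be the projection, and put
$$\F^{n,p}=\A_1^{n,p}/\p\A_0^{n,p},\qquad\F^p=\prod_n\F^{n,p}.$$
Elements of $\F^p$ give alternating maps $U[t]^p\to\Alg(V)$.

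For $X\in\F^p$, let $D_X$ be the derivation of $\A$ that commutes with $\p$ and
is given by the variational derivatives
$$D_Xu_i=\frac{\delta X}{\delta\theta^i},\qquad
D_X\theta^i=(-1)^p\frac{\delta X}{\delta u_i}.$$
We use three standard facts.
\begin{enumerate}
\item[(P1)] The Schouten bracket $[X,Y]=\int D_XY$ is a graded Lie bracket, and
$D_{[X,Y]}=\pm[D_X,D_Y]$. It maps $\F^{n,p}\times\F^{m,q}$ to
$\F^{n+m-1,p+q-1}$.
\item[(P2)] The space $\F^1$ consists of the even derivations of $V$ that
preserve weights and commute with $\p$. Their natural action on $\F^p$ is given
by the Schouten bracket.
\item[(P3)] The space $\F^2$ consists of the homogeneous skew-symmetric
$\gl$-brackets on $V$ that satisfy the Leibniz rule. A bracket corresponds to
the element $P$ for which $P(x,y)$ is the bracket of the modes $x$ and $y$. The
Jacobi identity is equivalent to $[P,P]=0$.
\end{enumerate}

Let $P_0\in\F^{0,2}$ be the bracket $\pb ab=\gl^{2\Delta-1}(a,b)$. We write
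$F^\cl(U)$ for $V$ with this bracket, and $D_0=D_{P_0}$. Thus
$$D_0a=\pm(H\theta,a)\quad(a\in U),\qquad D_0\theta=0,$$
where $H$ acts on $\theta$ by the corresponding powers of $\p$. The operator
$D_0$ has square zero and maps $\F^{n,p}$ to $\F^{n-1,p+1}$. We denote its
cohomology at $\F^{n,p}$ by $\mathcal H^{n,p}$.

\subsection{The cohomology of a free bracket}

\begin{proposition}\label{coh}
\begin{enumerate}
\item[{\rm (i)}] $\mathcal H^{n,p}=0$ for $n\neq1$.
\item[{\rm (ii)}] A cocycle $X\in\F^{1,p}$ maps $\fg^p$ into $\fg$, and
restriction to $\fg^p$ gives an isomorphism $\mathcal H^{1,p}\simeq T^p$.
\item[{\rm (iii)}] Let $X\in k\ot\F^{1,2}$ be a cocycle with coefficients in a
ring $k$, and let $c\in k\ot T^2$ be its class. Then $[X,X]$ is a coboundary
if and only if $c$ satisfies the Jacobi identity.
\item[{\rm (iv)}] The cocycles in $\F^1$ are the infinitesimal isometries
of~$U$.
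\end{enumerate}
\end{proposition}

\proof Both $D_0$ and $\p$ preserve the multiset of the numbers $\Delta_i$
attached to the variables in a monomial. Our complexes are therefore products
of finite-dimensional ones, and we may argue in each factor.

The derivation $D_0$ maps the span of the $\p^ju_i$ isomorphically onto the
span of the $\p^j\theta^i$ with $j\geq2\Delta_i-1$. So $(\A,D_0)$ is a Koszul
complex. Its cohomology lies in degree $n=0$, and is freely generated by the
$\p^j\theta^i$ with $j\leq2\Delta_i-2$. Evaluating on $\fg$ and setting $t=0$,
we obtain
\begin{equation}\label{koszul}
H(\A,D_0)=\Lambda\fg^*,
\end{equation}
the algebra of alternating forms on $\fg$. The part of weight $w$ is dual to
the $w$-eigenspace of $\frac12h$ in $\Lambda\fg$, and $\p$ acts as the
transpose of $-f$. Since $f$ is injective on the $1$-eigenspace, the map
$$\p:(\Lambda\fg^*)_0\to(\Lambda\fg^*)_1$$
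is surjective. Its kernel is the space of $\fsl_2$-invariant forms. The long
exact sequence of
$$0\to\A_0/\C\stackrel{\p}{\longrightarrow}\A_1\to\F\to0$$
now proves (i). It also shows that the connecting map identifies
$\mathcal H^{1,p}$ with the invariant alternating $(p+1)$-forms.

To prove (ii), we compute the connecting map. Integrating by parts, write
$X=\int B(\theta)$ with $B(\theta)=\sum B^i(\theta)u_i$. The cocycle condition
says that $(H\theta,B(\theta))=\p C(\theta)$ for some $C$, and the connecting
map sends $X$ to the restriction of $\pm C$ to $\fg$. Let
$x_1,\dots,x_p\in\fg$ and $y=X(x_1,\dots,x_p)\in U[t]$. For any
$x_0\in U[t]$, evaluation gives $(Hx_0,y)=\delta C(x_0,\dots,x_p)$. By
(\ref{lagrange}),
$$(Hy,x_0)=\delta\big((x_0|y)-C(x_0,\dots,x_p)\big).$$
As a differential operator in $x_0$, the left side has order zero. The right
side has positive order unless the expression in parentheses vanishes. Hence
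$Hy=0$ and $C(x_0,\dots,x_p)=(x_0|y)$, which gives (ii).

The derivation $D_X$ supercommutes with $D_0$ and sends $\theta$ to
$\pm B(\theta)$. It therefore induces a derivation of (\ref{koszul}) whose
restriction to $\fg^*$ is, up to sign, the transpose of the class of $X$. In
particular, the class of $X$ vanishes if and only if this derivation does. For
$p=2$, the derivation is the Chevalley--Eilenberg operator of $c$, up to sign.
Since $D_{[X,X]}=\pm2D_X^2$, this proves (iii).

For (iv), note that $\F^{0,1}=0$, because $U$ has positive weights. A cocycle
in $\F^{n,1}$ with $n\geq2$ is the coboundary of an element of $\F^{n+1,0}$.
This space is zero, since a product of three fields has weight at least
$\frac32$. A cocycle in $\F^1$ is thus a $\C[\p]$-linear endomorphism of $M$
that is skew for the pairing (\ref{twopoint}). It preserves $U$ by the last
paragraph of the proof of Proposition \ref{free}. The converse is clear. \qed

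\subsection{The classical classification}

By Proposition \ref{free}, a simple algebra of CFT type is given by a space of
fields $U$ and an element
$$P=P_0+P_1+P_2+\cdots,\qquad P_n\in\F^{n,2},$$
with $[P,P]=0$. This equation is equivalent to
\begin{equation}\label{MC}
D_0P_m=-\tfrac12\sum_{i+j=m,\ i,j\geq1}[P_i,P_j]\qquad(m\geq1).
\end{equation}
In particular, $P_1$ is a cocycle. Let $c(P)\in T^2$ be its class. Thus
$c(P)(x,y)$ is the linear part of the bracket of the modes $x,y\in\fg$, which is
the construction of \cite{BW}. By (\ref{MC}) with $m=2$ and Proposition
\ref{coh}(iii), $c(P)$ satisfies the Jacobi identity.

\begin{theorem}\label{classical}
The assignment $(V,P)\mapsto\big((\fg,c(P)),U_{1/2}\big)$ is an equivalence
from the groupoid of simple Poisson vertex superalgebras of CFT type to the
groupoid of pairs consisting of a quadratic $\fsl_2$-algebra and a symplectic
superspace.
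\end{theorem}

\proof Let $G$ be the group of automorphisms of the graded differential
algebra $V$ that induce the identity on $\fm/\fm^2$. An element of weight $w$
has degree at most $2w$. Hence the elements of $G$ are the $\exp X$ with
$X\in\prod_{n\geq2}\F^{n,1}$, and the infinite sums and products below are
finite on each weight space. If $X\in\F^{m+1,1}$, then $\exp X$ fixes
$P_0,\dots,P_{m-1}$ and changes $P_m$ by $\pm D_0X$. In particular, $G$ does
not change $c(P)$.

By Proposition \ref{free}, every isomorphism of our algebras is an element of
$G$ followed by the map induced by an isometry of spaces of fields. So the
assignment is a functor, and three statements remain to be proved.

\medskip

{\em Step 1: Every $c\in T^2$ that satisfies the Jacobi identity is of the form
$c(P)$.}

Choose a cocycle $P_1$ with class $c$. Suppose that $P_1,\dots,P_{m-1}$ satisfy
(\ref{MC}). The right side of the $m$th equation lies in $\F^{m-1,3}$, and it
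is a cocycle by the Jacobi identity for the Schouten bracket. It is a coboundary
by Proposition \ref{coh}(iii) if $m=2$, and by Proposition \ref{coh}(i) if
$m>2$. Thus $P_m$ exists.

\medskip

{\em Step 2: If $c(P)=c(P')$, then some element of $G$ carries $P$ to $P'$.}

Suppose that $P_i=P_i'$ for $i<m$, where $m\geq1$. By (\ref{MC}),
$P_m-P'_m$ is a cocycle. It is a coboundary by hypothesis if $m=1$, and by
Proposition \ref{coh}(i) if $m>1$. After applying $\exp X$ for a suitable
$X\in\F^{m+1,1}$, we have $P_m=P_m'$. We continue by induction on $m$.

\medskip

{\em Step 3: The stabilizer of $P$ in $G$ is trivial.}

If $\exp X$ fixes $P$, then the component of $X$ of lowest degree is a cocycle
in some $\F^{n,1}$ with $n\geq2$. It vanishes by Proposition \ref{coh}(iv).
\qed

\subsection{Deformations of free fields}\label{secFree}

Assume now that $\dim U<\infty$. The {\em generalized free field algebra}
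$F(U)$ is the vertex superalgebra generated by $U$ with the relations
$$\lb ab=\gl^{2\Delta-1}(a,b)\qquad(a\in U_\Delta,\ b\in U).$$
The operators $a_{(j)}$ with $a\in U$ and $j<0$ commute with each other, and
they identify $F(U)$ with the Fock space $S(M)$. Under this identification,
{\em $\p$ and the $a_{(j)}$ with $a\in U$ and $j\geq0$ act in the same way on
$F(U)$ and on $F^\cl(U)$.} In particular $F(U)$ is simple, by the argument in
Proposition \ref{free}.

A {\em deformation} of $F(U)$ over a complete local ring $k$ is a
$\frac12\Z_+$-graded vertex superalgebra $\V$ over $k$, whose weight spaces are
free of finite rank, together with an isomorphism $\V/\fp\V\simeq F(U)$.
Isomorphisms of deformations induce the identity on $F(U)$.

\begin{lemma}\label{loworder}
\begin{enumerate}
\item[{\rm (i)}] A deformation of $F(U)$ over $\C[\eps]$ has a {\em class} in
$T^2$. This defines an injective linear map from the space of isomorphism
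classes of such deformations to $T^2$.
\item[{\rm (ii)}] The even derivations of $F(U)$ that preserve weights are the
infinitesimal isometries of $U$.
\item[{\rm (iii)}] Let $\V$ be a deformation over a ring $k$ with $\fp^3=0$.
Let $c\in\fp\ot T^2$ be any lift of the class of $\V/\fp^2\V$, which lies in
$\fp/\fp^2\ot T^2$. Then $c$ satisfies the Jacobi identity.
\end{enumerate}
\end{lemma}

\proof (i) Lift $U$ to a graded subspace of the deformation, and write
$$\lb ab=\gl^{2\Delta-1}(a,b)+\eps\gamma_\gl(a,b),\qquad
\gamma_\gl(a,b)\in S(M)[\gl].$$
Then $\gamma$ defines an element of $\F^2$. By skew-symmetry, the Jacobi
identity for three generators involves only $\gamma$, $\p$, and the operators
$a_{(j)}$ with $a\in U$ and $j\geq0$. It is thus the same equation as for the
Poisson bracket $P_0+\eps\gamma$, namely $D_0\gamma=0$. For the same reason,
replacing the lifts $a$ by $a+\eps X(a)$ changes $\gamma$ by $\pm D_0X$.
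Proposition \ref{coh} now gives a class in $T^2$, which depends linearly on the
deformation. If it vanishes, we can choose lifts with $\gamma=0$. They generate
a copy of $F(U)$, and the deformation is trivial.

(ii) The restriction of such a derivation to $U$ is a cocycle in $\F^1$. Apply
Proposition \ref{coh}(iv).

(iii) Choose a cocycle $P_1\in\fp\ot\F^{1,2}$ with class $c$. By the proof of
(i), the generators can be lifted so that their brackets are given by
$P_0+P_1+\gamma$, with $\gamma\in\fp^2\ot\F^2$. The values of $P_1$ are linear
in the generators and their derivatives, and $\fp\gamma=0$. So the Jacobi
identity is again the same as in the Poisson case, and reads
$D_0\gamma+\frac12[P_1,P_1]=0$. Apply Proposition \ref{coh}(iii). \qed

\section{Drinfeld--Sokolov reduction over rings}\label{secDS}

In this section $\dim U<\infty$ and $U_{1/2}=0$, so that $U$ is the kernel of
$f$ on $\fg$. Let $k$ be a ring, and let $c\in k\ot T^2$ satisfy the Jacobi
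identity. We write $\fg_c$ for $k\ot\fg$ with the bracket $[y,z]=c(y,z)$.

\subsection{The reduction}\label{secRed}

Let $y_\alpha$ be a homogeneous basis of $\fn=\fg_{>0}$. Consider the vertex
superalgebra $C$ over $k$ freely generated by fields $J^y$ ($y\in\fg$) and
$\Phi^y$ ($y\in\fg_{1/2}$), and by ghosts $\psi_y$ ($y\in\fn$) and
$\varphi^\alpha$ of reversed parity. Their nonzero brackets are
\begin{align*}
\lb{J^y}{J^z}&=J^{[y,z]}+(fy|z)+\gl(y|z),\\
\lb{\Phi^y}{\Phi^z}&=-(fy|z),\qquad\lb{\psi_{y_\alpha}}{\varphi^\alpha}=1.
\end{align*}
The Jacobi identity holds because $f$ is a skew derivation of $\fg_c$. We extend
$\Phi$ and $\psi$ by zero on the other $\fg_j$. For $y\in\fg_j$, the fields
$J^y$, $\Phi^y$ and $\psi_y$ have weight $1-j$, and $\varphi^\alpha$ has weight
$j$ if $y_\alpha\in\fg_j$. The ghosts $\varphi$ and $\psi$ have cohomological
degrees $1$ and $-1$.

The fields $J^y+\Phi^y$, for $y\in\fn$, are currents of level zero, and the
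Killing form of $\fn$ vanishes because $\fn$ is positively graded. Hence
$$d=\Big(\sum_\alpha:\varphi^\alpha(J^{y_\alpha}+\Phi^{y_\alpha}):
-\tfrac12\sum_{\alpha,\beta}:\varphi^\alpha\varphi^\beta
\psi_{[y_\alpha,y_\beta]}:\Big)_{(0)}$$
has square zero. We define
$$W(\fg_c)=H^0(C,d).$$
The same formulas in a Poisson vertex superalgebra define $W^\cl(\fg_c)$.

\begin{remark}\label{usual}{\em
Suppose that $k=\C$ and that the action comes from a homomorphism
$\fsl_2\to\fg_c$. Then the fields $J^y+(f|y)$ are ordinary affine currents of
level $\kappa=(\ |\ )$, and $(C,d)$ is the complex of \cite{KRW} for the
element $-f$, which is conjugate to $f$. So $W(\fg_c)$ is the universal
$W$-algebra $W^\kappa(\fg_c,f)$.}
\end{remark}

\begin{proposition}\label{structure}
The algebras $W(\fg_c)$ and $W^\cl(\fg_c)$ are freely generated over $k$ by
fields with the weights and parities of a basis of $U$. Their formation
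commutes with base change.
\end{proposition}

\proof We follow \cite[\S4]{KW}. For $y\in\fg$ put
$\wh J^y=J^y-\sum_\beta:\varphi^\beta\psi_{[y,y_\beta]}:$, and let $\pi$ be the
projection of $\fg$ onto $\fg_{\leq0}$. The Wick formula and the Jacobi identity
give, for $y,z\in\fn$,
$$d\psi_y=\wh J^y+\Phi^y,\qquad\lb{d\psi_y}{\psi_z}=\psi_{[y,z]}.$$
For $y,z\in\fg_{\leq0}$, they give
$\lb{\wh J^y}{\wh J^z}\in\wh J^{[y,z]}+k\gl$ and
$\lb{\wh J^y}{\varphi^\alpha}\in\sum k\varphi^\beta$, as well as
$$d\wh J^y\in\sum_\alpha(fy_\alpha|y)\varphi^\alpha
+\sum_\alpha:\varphi^\alpha\big(\wh J^{\pi[y_\alpha,y]}-\Phi^{[y_\alpha,y]}\big):
+\sum_\alpha k\,\p\varphi^\alpha.$$
Moreover $d\Phi^y=-\sum(fy_\alpha|y)\varphi^\alpha$ for $y\in\fg_{1/2}$, and
$d\varphi^\alpha$ is quadratic in the $\varphi^\beta$.

Let $C^+$ be generated by the $\psi_y$ and $d\psi_y$. Let $C^-$ be generated by
the $\wh J^y$ with $y\in\fg_{\leq0}$, the $\Phi^y$ and the $\varphi^\alpha$.
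Both are subcomplexes, and by the PBW theorem the normally ordered product is an
isomorphism of complexes $C^+\ot_kC^-\to C$. By symmetrization, $C^+$ is the
symmetric algebra of a contractible complex, so it is homotopy equivalent to
$k$. Thus $H(C)=H(C^-)$.

The generators of $C^-$ have positive weights. Each weight space of $C^-$ is
therefore a finite complex of free $k$-modules of finite rank, in cohomological
degrees $\geq0$. Define an increasing filtration by assigning the value
$\Delta-\frac14$ to a generator of weight $\Delta$ and to all its derivatives.
The associated graded algebra is free commutative. Its differential retains only
the terms $(fy_\alpha|y)\varphi^\alpha$, so up to signs it is induced by the
surjection
$$f:\fg_{\leq1/2}\to\fg_{\leq-1/2}\simeq\fn^*,$$
whose kernel is $U$. Its cohomology is $k\ot S(M)$, in cohomological degree $0$.
Hence $C^-$ is exact in positive degrees, and the associated graded algebra of
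$H^0(C^-)$ is $k\ot S(M)$. A finite complex of free modules that is exact except
at its first term splits, so $H^0$ commutes with base change. The classical case
is the same, with multiple contractions omitted. \qed

\subsection{The reduction to first order}

\begin{proposition}\label{firstorder}
For the zero bracket, $W(\fg_c)=F(U)$ and $W^\cl(\fg_c)=F^\cl(U)$. For any
$c\in T^2$, the deformation $W(\fg_{\eps c})$ has class $c$. Likewise, in any
lifted generators, the bracket of $W^\cl(\fg_{\eps c})$ is $P_0+\eps\gamma$,
where $\gamma$ is a cocycle with class $c$.
\end{proposition}

\proof We treat both cases at once. Let $(C_0,d_0)$ be the complex for the zero
bracket. For $a\in U_\Delta$ and $n=2\Delta-1$, put
$$\wt a=\sum_{j=0}^{n-1}(-\p)^{(j)}J^{a_j}.$$
Since $fa_j=-ja_{j-1}$, the following sum telescopes in $C_0$:
$$\lb{\wt a}{J^y}=\sum_{j=0}^{n-1}\gl^{(j)}\big((\gl+f)a_j\,|\,y\big)
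=\frac{\gl^n}{(n-1)!}(a_{n-1}|y)=\gl^n(a,y(0)).$$
Here $y\in\fg$ is viewed as a $U$-valued polynomial. It follows that
$\lb{\wt a}{\wt b}=\gl^n(a,b)$.

Let $M'$ be the $\C[\p]$-span of the $J^y$ with $y(0)=0$, of the $\Phi^y$, and
of the ghosts. It contains $J^y$ for all $y\in\fn$, it is stable under $d_0$,
and it commutes with the $\wt a$. In particular $d_0\wt a=0$. Identifying $a$
with $\wt a$, we have $C_0=S(M\oplus M')$ as a Fock space. Let
$r:C_0\to S(M)$ be the map that sets $M'$ equal to zero. It kills $d_0C_0$, it
is the identity on $S(M)$, and it commutes with $\p$ and with the
$\wt a_{(j)}$ for $j\geq0$. So $S(M)$ embeds in $H^0(C_0)$. The two have the
same graded dimension by Proposition \ref{structure}. This proves the first
statement, and shows that $r$ sends a cocycle to its cohomology class.

Now take the bracket $\eps c$, and choose $d$-closed lifts $\wt a+\eps X(a)$.
The coefficient of $\eps$ in the bracket of two such lifts is
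$$\gamma'_\gl(a,b)+\lb{X(a)}{\wt b}+\lb{\wt a}{X(b)},$$
where $\gamma'$ comes from the terms $J^{c(y,z)}$ in the brackets of currents.
Applying $r$, we see that the cocycle of the deformation is cohomologous to
$r\gamma'\in\F^{1,2}$. By Proposition \ref{coh}(ii), it remains to evaluate
$r\gamma'$ on $\fg\times\fg$.

The modes of the currents form the space $\fg\ot\C[t]$, on which $\gamma'$ is
given by applying $c$ pointwise in $t$. The mode $\wt a\ot t^i$, for $i<n$,
equals $\sum_ja_j\ot\delta^{(j)}(t^i)=e^{-tf}a_i$. So every $x\in\fg$, as a mode
of the fields $\wt a$, equals $e^{-tf}x$. Since $f$ is a derivation of $c$, we
have $c(e^{-tf}x,e^{-tf}y)=e^{-tf}c(x,y)$. The right side is the mode $c(x,y)$
of the fields $\wt a$, and it is fixed by $r$. \qed

\noindent{\bf Proof of Theorem \ref{A}\ \ } In view of Theorem
\ref{classical}, it suffices to show that for $k=\C$ the algebra
$W^\cl(\fg_c)$ is simple of CFT type, with Lie superalgebra $\fg_c$. Tensoring
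with $F^\cl(E)$ does not change this Lie superalgebra.

Consider $W^\cl(\fg_{zc})$ over $\C[z]$. Give the generators of $C$ degree $1$,
and $z$ degree $-1$. The $\gl$-bracket then has degree $-2$, and $d$ has
degree $0$. Lift the $\wt a$ to cohomology classes of degree $1$. They are free
generators by the graded Nakayama lemma, and by homogeneity their bracket has
the form $\sum z^nP_n$ with $P_n\in\F^{n,2}$. By Proposition \ref{firstorder},
$P_0$ is the free bracket and $P_1$ has class $c$. Now set $z=1$ and use
Proposition \ref{free}. \qed

\section{The quantum classification}

\subsection{The versal deformation}

Let $U$ be any finite-dimensional space of fields, with wedge $\fg$, and put
$E=U_{1/2}$ and $T=T^2$. Theorem \ref{B} is the following statement.

\begin{theorem}\label{versal}
Let $k$ be a complete local ring. Every deformation of $F(U)$ over $k$ is
isomorphic to $W(\fg_c)\ot F(E)$ for some $c\in\fp\ot T$ that satisfies the
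Jacobi identity. Every isomorphism of deformations
$$W(\fg_c)\ot F(E)\to W(\fg_{c'})\ot F(E)$$
is induced by a unique graded isometry of $k\ot U$ that is congruent to the
identity modulo $\fp$ and carries $c$ to $c'$.
\end{theorem}

\proof Let $k'\to k\leftarrow k''$ be maps of Artinian local rings, the second
one surjective. Deformations over $k'\times_kk''$ are equivalent to pairs of
deformations over $k'$ and $k''$ with an isomorphism over $k$, as one sees by
taking fibre products of weight spaces. By Lemma \ref{loworder}(i) and
Proposition \ref{firstorder}, the tangent space of our deformation problem is
$T$, which is finite-dimensional. Under these two conditions, the theorems of
Schlessinger and Rim \cite{Sch,Ri} give the following.
\begin{enumerate}
\item[(a)] There is a deformation over a complete local ring $R$, with
cotangent space $T^*$, from which every deformation is obtained by base change.
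\item[(b)] Let $\fa\subseteq\fp$ be a one-dimensional ideal of an Artinian local
ring $k$. The liftings to $k$ of a deformation over $k/\fa$, up to isomorphism
of liftings, form a torsor under $\fa\ot T$ if any exist. This structure is
natural in the deformation problem.
\end{enumerate}

Let $\wh S=\C[[T^*]]$, with maximal ideal $\mathfrak q$, and let
$c_{\rm un}\in\mathfrak q\ot T$ be the tautological element. Let
$I_0\subseteq\wh S$ be the ideal generated by the coefficients of the Jacobi
identity for $c_{\rm un}$. These coefficients are quadratic forms, so
\begin{equation}\label{quadrics}
I_0\cap\mathfrak q^3=\mathfrak qI_0.
\end{equation}

By (a), the deformation $W(\fg_{c_{\rm un}})\ot F(E)$ over $\wh S/I_0$ is
induced by a map $R\to\wh S/I_0$. This map is the identity on cotangent spaces
by Proposition \ref{firstorder}, so it is onto. Lifting the coordinates of
$\wh S/I_0$ to $R$, we can write $R=\wh S/I$ with
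$$I\subseteq I_0,$$
in such a way that our map is the natural projection. On the other hand, Lemma
\ref{loworder}(iii), applied over $\wh S/(I+\mathfrak q^3)$, shows that
$$I_0\subseteq I+\mathfrak q^3.$$
These two inclusions and (\ref{quadrics}) give $I_0=I+\mathfrak qI_0$. By
Nakayama's lemma $I=I_0$. Hence $W(\fg_{c_{\rm un}})\ot F(E)$ is itself the
deformation in (a), and the first statement follows by base change.

Because of the uniqueness assertion, it is enough to prove the second statement
for Artinian $k$. We use induction on the length. Let $\phi$ be an isomorphism,
and let $\fa$ be as in (b). Modulo $\fa$, the map $\phi$ is induced by a unique
isometry. Lift this isometry to $k$ and compose $\phi$ with the inverse of the
lift. We may then assume that $c\equiv c'$ and $\phi\equiv1$ modulo $\fa$. By
(b) and Proposition \ref{firstorder}, the two liftings differ by
$c'-c\in\fa\ot T$. They are isomorphic, so $c=c'$. Now $\phi-1$ is a derivation
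of $F(U)$ with coefficients in $\fa$, and it comes from a unique infinitesimal
isometry by Lemma \ref{loworder}(ii). \qed

\subsection{Algebraic families}

We first make precise the terms in Theorem \ref{Cthm}. Let $B$ be a smooth
irreducible affine curve. A {\em family} is a $\frac12\Z_+$-graded vertex
superalgebra $\V$ over $\C[B]$, strongly generated by finitely many elements,
whose weight spaces are projective of finite rank. Let $\hbar$ be a local
parameter at $b_0\in B$. If the fibre $\V_{b_0}$ is commutative, then
$\hbar^{-1}\lb ab$ induces a Poisson $\gl$-bracket on it. This Poisson vertex
superalgebra is the {\em classical limit} at $b_0$.

\medskip

\noindent{\bf Proof of Theorem \ref{Cthm}\ \ } Embed $\C[B]$ in $\C[[z]]$ by
expanding at the given point $b_0$, with $\hbar=z^2$, and put $K=\C((z))$.

\medskip

{\em Step 1: For some $c\in z\C[[z]]\ot T$, there is an isomorphism}
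\begin{equation}\label{generic}
K\ot_{\C[B]}\V\simeq K\ot_{\C[[z]]}\big(W(\fg_c)\ot F(E)\big).
\end{equation}

If $\V_{b_0}=F(U)$, this follows from Theorem \ref{versal}. Suppose instead that
the classical limit is simple of CFT type. By Proposition \ref{free} it is
$S(M)$, with a bracket $P=\sum P_n$ and with $\dim U<\infty$. Lift a basis of
$U$ to elements $u_i$ of $\V$. By Nakayama's lemma, the ordered monomials in
their derivatives are a basis of $\C[[\hbar]]\ot\V$.

Put $v_i=u_i/z$, and let $\V'$ be the $\C[[z]]$-span of the ordered monomials in
the derivatives of the $v_i$. In $\lb{v_i}{v_j}=\hbar^{-1}\lb{u_i}{u_j}$, the
coefficient of such a monomial of degree $n$ lies in $z^n\C[[z^2]]$. In
particular these brackets lie in $\V'[\gl]$. The usual reordering argument, by
induction on the sum of the weights of the generators in a monomial \cite{DK1},
shows that $\V'$ is a vertex subalgebra. Modulo $z^2$ its brackets are given by
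$P_0+zP_1$. So $\V'$ is a deformation of $F(U)$, and Theorem \ref{versal} gives
(\ref{generic}). By Proposition \ref{firstorder},
\begin{equation}\label{leading}
c\equiv z\,c(P)\pmod{z^2}.
\end{equation}

\medskip

{\em Step 2: The isomorphism specializes to almost all fibres.}

Let $A\subseteq K$ be a finitely generated $\C[B]$-algebra containing the
coordinates of $c$. By Proposition \ref{structure}, both sides of
(\ref{generic}) have natural $A$-forms, each strongly generated by finitely many
elements. Enlarge $A$ so that the generators of each form are carried into the
other. Then (\ref{generic}) restricts to an isomorphism of $A$-forms. The map
${\rm Spec}\,A\to B$ is dominant, so its image misses only finitely many points.
Specializing at closed points of ${\rm Spec}\,A$ proves the first assertion of
the theorem.

\medskip

{\em Step 3: The semisimple case.}

By (\ref{leading}), $c/z$ is an $\fsl_2$-equivariant formal deformation of the
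semisimple Lie algebra $\fg=(\fg,c(P))$. It is equivariantly trivial, because
$H^2(\fg,\fg)=0$ and $\fsl_2$ acts semisimply on cochains. So over $K$, the Lie
algebra $\fg_c$ with its $\fsl_2$-action is isomorphic to $K\ot\fg$. Adjoin to
$A$ the matrix entries of this isomorphism and of its inverse. Every
specialization of $\fg_c$ is then $\fg$ with some invariant form $\kappa$. The
action of $\fsl_2$ on $\fg$ is inner, and Remark \ref{usual} applies. \qed

\section{Examples and applications}

In this section $V$ is a simple Poisson vertex superalgebra of CFT type, with
space of fields $U$ and quadratic $\fsl_2$-algebra $\fg$.

\subsection{Algebras with a Virasoro element}\label{secVir}

\begin{corollary}\label{inner}
If $V$ has a Virasoro element, then the action of $\fsl_2$ on $\fg$ comes from a
homomorphism $\fsl_2\to\fg$. If $V$ is also finitely generated, it is the tensor
product of an ordinary classical $W$-algebra of $(\fg,f)$ with free fields of
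weight $\frac12$.
\end{corollary}

\proof Write $L\in\ell+\p V+\fm^2$ with $\ell\in U_2\subseteq\fg$. For
$y\in\fg$, we have $[L\ot1,y]=-\delta y=fy$ in $\Alg(V)$. Compare the components
of degree $1$. The part of $L$ in $\p V$ gives the zero mode. The part in
$\fm^2$ can contribute only through $P_0$, and $y$ is central for $P_0$. Hence
$fy=[\ell,y]$ in $\fg$. The inner derivations form an ideal, so all of $\fsl_2$
acts by inner derivations. This action lifts to $\fg$, because central
extensions of $\fsl_2$ split. Now apply Theorem \ref{A}. \qed

\begin{corollary}
Suppose that $V$ has a Virasoro element, that $U_{1/2}=U_1=0$, and that
$\dim U_2=1$. Then $\fg$ is simple.

In particular, a simple Poisson vertex algebra generated by a nonzero Virasoro
element and finitely many even primary fields of weight greater than $2$ is a
classical $W$-algebra of a simple Lie algebra. For each number of generators,
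these algebras form finitely many one-parameter families.
\end{corollary}

\proof The image $\fs$ of $\fsl_2$ is the whole isotypic component of spin $1$
in $\fg$, and $\fg$ has no nonzero $\fs$-invariants. Let $\mathfrak i$ be an
ideal. If $\fs\subseteq\mathfrak i$, then $\fg=[\fs,\fg]\subseteq\mathfrak i$.
Otherwise $\mathfrak i$ has no summand of spin $1$, so
$\fs\subseteq\mathfrak i^\perp$. Since $[\mathfrak i^\perp,\mathfrak i]=0$, the
ideal $\mathfrak i$ consists of $\fs$-invariants and is zero.

In the even, finitely generated case, the form is a multiple of the Killing
form. The number of free generators is $\dim\fg^f\geq{\rm rank}\,\fg$, which
leaves finitely many pairs $(\fg,f)$. \qed

\subsection{Automorphisms}

By Theorem \ref{classical}, the automorphism group of $V$ is the product of the
isometry group of $U_{1/2}$ and the group of automorphisms of $\fg$ that
preserve the form and commute with $\fsl_2$.

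\begin{example}{\em
The $N=2$ and $N=4$ algebras with nonzero central charge correspond to
$\fsl(2|1)$ and $\mathfrak{psl}(2|2)$ \cite{KW}. We recover the groups
$\C^\times\rtimes\Z/2\Z$ and
$\big({\bf SL}_2(\C)\times{\bf SL}_2(\C)\big)/\pm I$ that appear in \cite{KLP}.
It is shown there that one factor ${\bf SL}_2(\C)$ stays constant under base
change, and that this produces infinitely many twisted $N=4$ algebras. That
factor comes from the outer automorphisms of $\mathfrak{psl}(2|2)$.}
\end{example}

\subsection{The cohomology of a classical $W$-algebra}\label{secCoh}

The variational Poisson cohomology $H^p(V)$ is the cohomology of $\A/\p\A$ with
respect to $[P,\,\cdot\,]$, where all weights and parities are now allowed and
$p$ is the degree in $\theta$. For the affine and Virasoro algebras it was
computed in \cite{BDK}.

\begin{corollary}
If $V$ is finitely generated and has a Virasoro element, then
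$$H^p(V)\simeq H^p(\fg,\C)\oplus H^{p+1}(\fg,\C)\qquad(p\geq0).$$
In particular, the answer does not depend on the nilpotent element $f$.
\end{corollary}

\proof Filter $(\A,D_P)$ by total degree in $u$ and $\theta$. For fixed weight
and fixed $p$ the filtration is finite. By (\ref{koszul}) and the proof of
Proposition \ref{coh}(iii), the first page of the spectral sequence is the
Chevalley--Eilenberg complex of $\fg$. On it the total degree equals $p$, so all
later differentials vanish, and $H(\A,D_P)\simeq H(\fg,\C)$. This space is
concentrated in weight $0$, since $h$ is inner by Corollary \ref{inner}. Hence
$\p$ acts on it by zero. The long exact sequence of
$0\to\A/\C\to\A\to\A/\p\A\to0$ gives the result. \qed

\begin{remark}{\em
The limit in Theorem \ref{Cthm} is an essential hypothesis. Cosets and orbifolds
give families that are not freely generated \cite{BFH}, and our results do not
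apply to them, or to $W$-algebras that exist only at isolated central charges.
Also, while Theorem \ref{A} allows infinitely many generators, we have not proved
that the algebras attached to infinite-dimensional $\fg$ can be quantized.}
\end{remark}

\begin{thebibliography}{FORT}
\begin{small}

\bibitem[BDK]{BDK} B.~Bakalov, A.~De Sole and V.G.~Kac, Computation of
cohomology of Lie conformal and Poisson vertex algebras, {\em Selecta Math.}
{\bf 26} (2020).

\bibitem[BKV]{BKV} B.~Bakalov, V.G.~Kac and A.A.~Voronov, Cohomology of
conformal algebras, {\em Comm. Math. Phys.} {\bf 200} (1999), 561--598.

\bibitem[Bl]{Bl} R.J.~Blattner, Induced and produced representations of Lie
algebras, {\em Trans. Amer. Math. Soc.} {\bf 144} (1969), 457--474.

\bibitem[BFH]{BFH} J.~de Boer, L.~Feh\'er and A.~Honecker, A class of
$W$-algebras with infinitely generated classical limit, {\em Nuclear Phys. B}
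{\bf 420} (1994), 409--445.

\bibitem[BT]{BT} J.~de Boer and T.~Tjin, The relation between quantum $W$
algebras and Lie algebras, {\em Comm. Math. Phys.} {\bf 160} (1994), 317--332.

\bibitem[BS]{BS} P.~Bouwknegt and K.~Schoutens, $W$ symmetry in conformal field
theory, {\em Phys. Rep.} {\bf 223} (1993), 183--276.

\bibitem[BW]{BW} P.~Bowcock and G.M.T.~Watts, On the classification of quantum
$W$-algebras, {\em Nuclear Phys. B} {\bf 379} (1992), 63--95.

\bibitem[CLY]{CLY} H.~Chen, M.~Liu and Y.~Yang, Finite conformal models and the
Kac--van de Leur conjecture, arXiv:2611.29212.

\bibitem[CL]{CL} T.~Creutzig and A.R.~Linshaw, Trialities of $W$-algebras,
{\em Camb. J. Math.} {\bf 10} (2022), 69--194.

\bibitem[DK1]{DK1} A.~De Sole and V.G.~Kac, Freely generated vertex algebras
and non-linear Lie conformal algebras, {\em Comm. Math. Phys.} {\bf 254}
(2005), 659--694.

\bibitem[DK2]{DK2} A.~De Sole and V.G.~Kac, The variational Poisson cohomology,
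{\em Japan. J. Math.} {\bf 8} (2013), 1--145.

\bibitem[DKW]{DKW} A.~De Sole, V.G.~Kac and M.~Wakimoto, On classification of
Poisson vertex algebras, {\em Transform. Groups} {\bf 15} (2010), 883--907.

\bibitem[DS]{DS} V.G.~Drinfeld and V.V.~Sokolov, Lie algebras and equations of
Korteweg--de Vries type, {\em J. Soviet Math.} {\bf 30} (1985), 1975--2036.

\bibitem[FK]{FK} D.~Fattori and V.G.~Kac, Classification of finite simple Lie
conformal superalgebras, {\em J. Algebra} {\bf 258} (2002), 23--59.

\bibitem[FORT]{FORT} L.~Feh\'er, L.~O'Raifeartaigh, P.~Ruelle and I.~Tsutsui,
On the completeness of the set of classical $W$-algebras obtained from DS
reductions, {\em Comm. Math. Phys.} {\bf 162} (1994), 399--431.

\bibitem[FOT]{FOT} L.~Feh\'er, L.~O'Raifeartaigh and I.~Tsutsui, The vacuum
preserving Lie algebra of a classical $W$-algebra, {\em Phys. Lett. B}
{\bf 316} (1993), 275--281.

\bibitem[FF]{FF} B.~Feigin and E.~Frenkel, Quantization of the
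Drinfeld--Sokolov reduction, {\em Phys. Lett. B} {\bf 246} (1990), 75--81.

\bibitem[FL]{FL} E.S.~Fradkin and V.Ya.~Linetsky, Results of the classification
of superconformal algebras in two dimensions, {\em Phys. Lett. B} {\bf 282}
(1992), 352--356.

\bibitem[G]{G} E.~Getzler, A Darboux theorem for Hamiltonian operators in the
formal calculus of variations, {\em Duke Math. J.} {\bf 111} (2002), 535--560.

\bibitem[K]{K} V.G.~Kac, {\em Vertex algebras for beginners}, 2nd ed., Amer.
Math. Soc., 1998.

\bibitem[KLP]{KLP} V.G.~Kac, M.~Lau and A.~Pianzola, Differential conformal
superalgebras and their forms, {\em Adv. Math.} {\bf 222} (2009), 809--861.

\bibitem[KRW]{KRW} V.G.~Kac, S.-S.~Roan and M.~Wakimoto, Quantum reduction for
affine superalgebras, {\em Comm. Math. Phys.} {\bf 241} (2003), 307--342.

\bibitem[KW]{KW} V.G.~Kac and M.~Wakimoto, Quantum reduction and representation
theory of superconformal algebras, {\em Adv. Math.} {\bf 185} (2004), 400--458.

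\bibitem[KQ]{KQ} V.~Kovalchuk and F.~Qi, First-order deformations of freely
generated vertex algebras, arXiv:2408.16309.

\bibitem[LZ]{LZ} S.-Q.~Liu and Y.~Zhang, Jacobi structures of evolutionary
partial differential equations, {\em Adv. Math.} {\bf 227} (2011), 73--130.

\bibitem[Ri]{Ri} D.S.~Rim, Formal deformation theory, Expos\'e VI in {\em SGA
7 I}, Lecture Notes in Math. {\bf 288}, Springer, 1972.

\bibitem[Sch]{Sch} M.~Schlessinger, Functors of Artin rings, {\em Trans. Amer.
Math. Soc.} {\bf 130} (1968), 208--222.

\end{small}
\end{thebibliography}

\end{document}
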